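\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\bW}{\mathbf W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Cov}{\operatorname{Cov}}

\title{A limit law for thick points in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the square root of the largest normalized occupation measure of a disc of radius $\epsilon$, for planar Brownian motion stopped on leaving a domain, converges in law after centering. The limit is a Gumbel variable, shifted by the logarithm of the total mass of the critical Brownian multiplicative chaos. For simple random walk on $\Z^2$ we find the full extremal process of the numbers of visits, and a limit law for the number of visits to the most visited site in a fixed number of steps. This solves two problems of Rosen and, with a correction for clusters, proves a conjecture of Jego.
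\end{abstract}

\maketitle

\section{Introduction}

Run a planar Brownian motion $W_t$ from the origin up to the time $\theta$ at which it leaves $D$. Throughout, $D$ is a bounded Jordan domain which contains the origin and whose boundary has zero area. Thick points are centers of discs in which $W$ spends an unusually long time. They are measured by
\[
\mu_\theta(x,\epsilon)=\frac1{\pi\epsilon^2}\int_0^\theta 1_{\{|W_t-x|<\epsilon\}}\,dt,\qquad
\mu^*_\theta(\epsilon)=\sup_{x\in D}\mu_\theta(x,\epsilon).
\]
Put $m_\epsilon=\sqrt{2/\pi}\,(\log\epsilon^{-1}-\frac12\log\log\epsilon^{-1})$. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} showed that $\sqrt{\mu^*_\theta(\epsilon)}/m_\epsilon\to1$. For a disc, Rosen \cite{R} proved that $\sqrt{\mu^*_\theta(\epsilon)}-m_\epsilon$ is tight, and conjectured that it converges to a randomly shifted Gumbel variable. We prove this and identify the shift.

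The shift is given by Jego's critical Brownian multiplicative chaos. For a circle of center $u$ and radius $e^{-s}$ contained in $D$, let
\begin{equation}\label{circ}
X_s(u)^2=e^{s}\lim_{h\to0}\frac1{2h}\int_0^\theta 1_{\{||W_t-u|-e^{-s}|\le h\}}\,dt ,
\end{equation}
and put $X_s(u)=0$ for other circles. By \cite[Theorem 1.1]{J2} there is a random measure $\MM$ on $D$, almost surely nonatomic with $0<\MM(D)<\infty$, such that as $s\to\infty$
\begin{equation}\label{jego}
\sqrt s\,(2s-X_s(u))e^{2X_s(u)-2s}\,du\to\MM,\qquad s\,e^{2X_s(u)-2s}\,du\to\sqrt{2/\pi}\,\MM,
\end{equation}
weakly, in probability.

\begin{theorem}\label{thm-BM}
There is a constant $0<c_B<\infty$, not depending on $D$, such that for all real $z$
\[
\lim_{\epsilon\to0}\PP\Big(\sqrt{\mu^*_\theta(\epsilon)}-m_\epsilon\le z\Big)
=\EE\exp\big(-c_B\,\MM(D)\,e^{-2\sqrt{2\pi}\,z}\big).
\]
More generally, for every continuous function $f$ on $\overline D$,
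\[
\lim_{\epsilon\to0}\PP\Big(\sqrt{\mu_\theta(x,\epsilon)}\le m_\epsilon+f(x)\ \text{ for all }x\in D\Big)
=\EE\exp\Big(-c_B\int e^{-2\sqrt{2\pi}\,f}\,d\MM\Big).
\]
\end{theorem}

Now let $S$ be discrete time simple random walk on $\Z^2$ started at $0$, and let $L_N(y)$ be the number of its visits to $y$ before it leaves $ND$. Consider the point process on $\overline D\times(-\infty,\infty]$
\[
\eta_N=\sum_{y\in ND\cap\Z^2}\delta_{\left(y/N,\ \sqrt{\pi L_N(y)}-2\log N+\log\log N\right)} .
\]

\begin{theorem}\label{thm-RW}
There are a constant $0<c_S<\infty$ and a probability law $\DD$ on functions $\omega:\Z^2\to(-\infty,0]$ with $\omega(0)=0$ and $\omega(y)\to-\infty$ as $|y|\to\infty$, neither depending on $D$, with the following property. Jointly with the convergence of $S_{\lfloor 2N^2t\rfloor}/N$ to $W_t$, and in the vague topology,
\[
\eta_N\ \Longrightarrow\ \sum_i\sum_{y\in\Z^2}\delta_{(u_i,\,h_i+\omega_i(y))},
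\]
where, given $W$, the $(u_i,h_i,\omega_i)$ form a Poisson process of intensity $c_S\,\MM(du)\otimes 2e^{-2h}dh\otimes\DD(d\omega)$. In particular
\begin{equation}\label{maxRW}
\lim_{N\to\infty}\PP\Big(\max_y\sqrt{\pi L_N(y)}\le 2\log N-\log\log N+z\Big)=\EE\exp\big(-c_S\,\MM(D)\,e^{-2z}\big),
\end{equation}
and the rescaled position of a most visited site converges in law to a sample from $\MM/\MM(D)$.
\end{theorem}

For a square, \eqref{maxRW} is the limit law in \cite[Conjecture 1]{J2}. That conjecture also predicts a Poisson limit for $\eta_N$ itself, given $\MM$. Theorem \ref{thm-RW} shows that this is correct for the tops $(u_i,h_i)$ of the clusters, and that the clusters must be added.

Finally, let $L^*_k$ be the number of visits to the most visited site during the first $k$ steps. Erd\H os and Taylor \cite{ET} conjectured that $L^*_k\sim(\log k)^2/\pi$. This was proved in \cite{DPRZ}, and tightness of the centered $\sqrt{L^*_k}$ is the second problem posed in \cite[Section 1.2]{R}.

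\begin{theorem}\label{thm-ET}
For all real $z$,
\[
\lim_{k\to\infty}\PP\Big(\sqrt{\pi L^*_k}\le\log k-\log\log k+z\Big)=\EE\exp\big(-c_S\,\mathcal Z\,e^{-2z}\big).
\]
Here $0<\mathcal Z<\infty$ almost surely, and $\mathcal Z=\MM(D\setminus W[1,\theta])$ on $\{\theta>1\}$ for every disc $D$ centered at $0$.
\end{theorem}

\subsection{Background}
Measures on the subcritical thick points were constructed in \cite{BBK,AHS,J1}. On regular trees, limit laws for the maximal local time are due to Abe \cite{A} and to Biskup and Louidor \cite{BL2}; see the survey \cite{Bi}. For the related problem of cover times in two dimensions, tightness on the sphere was proved in \cite{BRZ}, and limit laws appear in the recent papers \cite{LS,DRZ,Z}.

Our proof counts small blocks that contain a very thick point, as Bramson, Ding and Zeitouni \cite{BDZ} did for the Gaussian free field. Barriers for concentric circles, and the decoupling of excursions from their endpoints, come from \cite{DPRZ,BK,BRZ,R}. The Bessel process of local times on circles is used as in \cite{J1,J2}. We make it exact for the walk by working on the cable graph, as Lupu \cite{Lu} did for isomorphism theorems.

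The main difference from \cite{R,DRZ} is that our blocks are large: they span about $n^{1/20}$ of the $n=\log\epsilon^{-1}$ scales. Above that size, entropic repulsion pays for all polynomial losses, so we need no control of the angles of excursions. Inside a block the local time is nearly Gaussian. We show this by a multiplicative version of the Lindeberg method with a smoothed maximum \cite{C,CCK}. The Gaussian field that arises for the discrete time walk is a free field with white noise removed, as in \cite{ABL}. Its analysis is modeled on the construction of the cluster law in \cite{BL1}. The proof ends with a Chen--Stein argument \cite{AGG} with random intensity.

Apart from classical facts, we use only \eqref{jego} and the tightness theorem of Ding, Roy and Zeitouni \cite{DiRZ}, stated in Section \ref{sec-gauss}.

\subsection{Open problems}
1. The constants $c_B,c_S$ are given by \eqref{const}, but we do not know their values. We also do not determine the exact right tail of the limit law, whose order was found in \cite{R}. That is now a question about the tail of $\MM(D)$.

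2. Does Theorem \ref{thm-ET} hold, with another constant, for all centered walks with enough moments? Our use of cables does not cover non-reversible walks.

\subsection{Structure of the paper}
Section \ref{sec-setup} treats the two processes in one framework and states the first moment estimate for a block. Section \ref{sec-upper} removes unlikely configurations, and Section \ref{sec-second} bounds second moments. The theorems are proved in Section \ref{sec-poisson}. The first moment estimate is proved in Sections \ref{sec-first} and \ref{sec-gauss}. Section \ref{sec-cont} contains a continuity estimate, and the Appendix the barrier estimates.

\subsection{Index of Notation}
Constants $0<c,C<\infty$ may change from line to line. They may depend on $D$ and on the thresholds of Section \ref{sec-models}. We write $v_+=\max(v,0)$ and $v_-=(-v)_+$.

\medskip
\begin{tabular}{ll}
$n,\ \mm,\ \bW,\ \tau,\ \ell(y),\ \xi_y,\ \kappa_i$ & Section \ref{sec-models}\\
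$B_x(s),\ X_s,\ Y_s,\ Z_s,\ \tau_x,\ \tau^+$ & Section \ref{sec-circles}\\
$T,\ \Delta,\ n',\ Q_x,\ \delta_n,\ \XX,\ \XX_\rho,\ E_x$ & Section \ref{sec-blocks}\\
$\PP^\circ,\ \RR_t,\ \chi_t,\ r(s),\ \OO_x$ & Section \ref{sec-exc}\\
$\BB^\pm_s,\ K_s,\ I_x,\ \lambda_x$ & \eqref{barr}, \eqref{Ilam}\\
$\Gamma,\ \psi,\ \phi_j,\ M,\ M^\xi$ & Section \ref{sec-field}
\end{tabular}

\section{Local times on circles}\label{sec-setup}

\subsection{The two models}\label{sec-models}
We refer to Brownian motion as model B and to the walk as model S. Let $n=\log\epsilon^{-1}$ or $n=\log N$ respectively; $n$ is real. We magnify space by $e^n$ and put $D_n=e^nD$ and $\mm=2n-\log n$.

In model B, $\bW$ is planar Brownian motion, $\tau$ is its exit time from $D_n$, and
\[
\ell(y)=2\int_0^\tau1_{\{|\bW_t-y|<1\}}\,dt .
\]
By scaling we may identify $\ell(y)$ with $2\pi\mu_\theta(\epsilon y,\epsilon)$. Note that $\mm=\sqrt{2\pi}\,m_\epsilon$.

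In model S, $\bW$ is Brownian motion on the cable graph, obtained by joining neighboring sites of $\Z^2$ by unit segments. The successive distinct sites that it visits form the walk $S$. We let $\tau$ be the time of its first visit to a site outside $D_n$, and $\ell(y)=\pi L_N(y)$ for $y\in\Z^2$.

Let $\overline\bW_t=e^{-n}\bW_{e^{2n}t}$ in model B and $\overline\bW_t=e^{-n}\bW_{2e^{2n}t}$ in model S. In model S the path $\overline\bW$ is asymptotically the same as $S_{\lfloor 2N^2t\rfloor}/N$ and converges in law to $W$. The rescaled $\tau$ converges jointly to $\theta$, since $W$ enters the exterior of a Jordan domain immediately after hitting its boundary.

Fix finitely many disjoint rectangles $R_i$ which cover a neighborhood of $\overline D$ and whose sides almost surely carry no $\MM$-mass. All but countably many horizontal and vertical lines can serve as sides. To each $y\in e^nR_i$ we attach a \emph{threshold} $\xi_y$. In model B it is a real constant $z_i$. In model S the $\xi_y$ are independent of each other and of $\bW$. For $y\in e^nR_i$ they have a common law, which is carried by a finite subset of $(-\infty,\infty]$ and is not concentrated at $\infty$. With $c_B,c_S,\DD$ as constructed in Section \ref{sec-gauss}, set
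\[
\kappa_i=c_Be^{-2z_i}\ \ \text{(model B)},\qquad
\kappa_i=c_S\int\EE\,e^{2\max_{y\in\Z^2}(\omega(y)-\xi^i_y)}\,\DD(d\omega)\ \ \text{(model S)},
\]
where the $\xi^i_y$ are i.i.d.\ with the $i$-th law. All three theorems follow from the next one.

\begin{theorem}\label{thm-main}
Let $H$ be a bounded function of a path on a compact time interval, Lipschitz for the uniform norm. In both models
\[
\lim_{n\to\infty}\EE\Big[H(\overline\bW);\ \sqrt{\ell(y)}\le\mm+\xi_y\text{ for all }y\in D_n\Big]
=\EE\Big[H(W)\exp\Big(-\sum_i\kappa_i\MM(R_i)\Big)\Big].
\]
\end{theorem}

\subsection{Circles and tail bounds}\label{sec-circles}
In model B let $a(y)=\log|y|$. In model S let $a$ be $\pi/2$ times the potential kernel of the walk, plus a constant, extended linearly to the cables. By \cite[Theorem 4.4.4]{LL} the constant can be chosen so that $a(y)=\log|y|+O(|y|^{-2})$. For a center $x$, which lies in $\Z^2$ in model S, put
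\[
B_x(s)=\{y:a(y-x)<n-s\},\qquad \partial B_x(s)=\{y:a(y-x)=n-s\}.
\]
These are essentially the disc and the circle of radius $e^{n-s}$. In both models $a(\bW_t-x)$ is exactly a time change of linear Brownian motion, reflected at $a(0)$ in model S. Let $X_s(x)^2$ be its local time at level $n-s$. In model B this is \eqref{circ}, up to scaling. We often omit $x$, and set
\[
Y_s=2s-X_s,\qquad Z_s=\sqrt{X_s}\,e^{2X_s-2s}.
\]

Local times are taken up to $\tau$ unless we say otherwise. If they are taken up to the exit time $\sigma$ of a bounded domain, then
\begin{equation}\label{green}
\EE_w\ell(y)=2\EE_w\bar a(\bW_\sigma-y)-2\bar a(w-y).
\end{equation}
Here $\bar a=a$ in model S, and $\bar a$ is the average of $a$ over unit discs in model B. By Tanaka's formula, \eqref{green} also holds for $X_s(x)^2$, with $\max(a(\cdot-x),n-s)$ in place of $\bar a(\cdot-y)$.

Let $A$ be a positive combination of such local times, or an occupation time, and let $g\ge\sup_w\EE_wA$. Kac's moment formula gives $\EE_wA^j\le j!\,g^{j-1}\EE_wA$. Hence, for $0<\alpha<1/g$ and $t>0$,
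\begin{equation}\label{kac}
\EE_we^{\alpha A}\le1+\frac{\alpha\,\EE_wA}{1-\alpha g},\qquad \PP_w(A\ge t)\le(1+t/g)\,e^{1-t/g}.
\end{equation}

Fix $d_0$ with $D\subset\{|u|<e^{d_0-2}\}$. We only use centers with $|x|\le e^{n+d_0-1}$. Let $\tau_x$ be the exit time of $B_x(-d_0)$ and $\tau^+$ that of $\{|y|<e^{n+d_0+1}\}$, so that $\tau\le\tau_x\le\tau^+$. Up to $\tau^+$ we may take $g=2n+C$ for $\ell(y)$ and $g=2s+C$ for $X_s^2$. So, up to any of these three times, for fixed $z$ and $1\le s\le n-1$,
\begin{gather}
\PP\big(\sqrt{\ell(y)}\ge\mm-z\big)\le C_z\,n^3e^{-2n},\qquad \PP(X_s\ge t)\le C(1+t^2)e^{-t^2/(2s+C)},\label{tail}\\
\EE e^{2X_s-2s}+\EE Z_s\le Cs^C,\qquad \EE\big[e^{2X_s-2s};Y_s>s^{3/4}\big]\le Ce^{-c\sqrt s}.\label{expmom}
\end{gather}

\subsection{Blocks}\label{sec-blocks}
Set
\[
T=n^{1/20},\quad \Delta=10\log n,\quad n'=n-T,\quad p=\lfloor e^{T-3\Delta}\rfloor,\quad \delta_n=p^2e^{-2n}.
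\]
Let $Q=[-q,q)^2$ with $q=\lfloor(1-n^{-10})p/2\rfloor$. The \emph{blocks} are the squares $Q_x=x+Q$ with $x\in p\Z^2$. They have area $|Q|\sim p^2$ and are at least $e^{T-4\Delta-1}$ apart.

Let $\XX$ be the set of $x\in p\Z^2$ such that $|x|\ge n^{-5}e^n$ and $Q_x$ meets $D_n$ and lies in a single $e^nR_i$. For such $x$ write $\kappa_x=\kappa_i$. Note that $|\XX|\le C/\delta_n$. Let $D^\rho$ be the set of points of $D$ at distance more than $\rho$ from $\partial D\cup\{0\}$, and $\XX_\rho=\XX\cap e^nD^\rho$. We only use $\rho$ for which $\partial D^\rho$ has zero area and almost surely zero $\MM$-mass.

Let $\LL=\lceil n^3\rceil^{-1}\Z^2$ in model B and $\LL=\Z^2$ in model S. Define
\[
E_x=\big\{\sqrt{\ell(y)}>\mm+\xi_y\text{ for some }y\in Q_x\cap\LL\big\}.
\]

\begin{lemma}\label{lem-net}
With probability tending to $1$, every $y\in D_n$ with $\sqrt{\ell(y)}>\mm+\xi_y$ lies in a block $Q_x$ with $x\in\XX$. In model B, moreover, this block contains a point $y'\in\LL$ with $\sqrt{\ell(y')}\ge\sqrt{\ell(y)}-1/n$.
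\end{lemma}

\begin{proof}
In model B let $y'$ be the lower left corner of the cell of $\LL$ containing $y$. Then $|\ell(y)-\ell(y')|$ is at most twice the time spent in an annulus around $y'$ of radius $1$ and width $Cn^{-3}$. For this functional $g\le Cn^{-2}$. By \eqref{kac} and a union bound, with high probability it is at most $1$ for all $y'$. In model S let $y'=y$. In both models, the points $y\in D_n$ outside the blocks indexed by $\XX$ give rise to at most $Cn^{-4}e^{2n}$ points $y'$. Now apply \eqref{tail} and a union bound.
\end{proof}

\subsection{Excursions and decoupling}\label{sec-exc}
Let $r<s\le n'$. An \emph{$(x,r,s)$-system} is a finite family of independent copies of $\bW$, started at given points of $B_x(r)\setminus B_x(s)$ and stopped on $\partial B_x(r)$. Local times are summed over the copies, which we run one after another. We write $\PP^\circ$ for the law of a system, and $\RR_t=\sigma(X_{t'}(x):t'\le t)$. Estimates under $\PP^\circ$ are uniform in $r$ and in the number and starting points of the copies. A \emph{crossing} from one circle to another runs from a hit of the first to the next hit of the second, the hits being taken alternately.

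\begin{lemma}\label{lem-RK}
In an $(x,r,s)$-system:

(a) Given $\RR_s$, the process $(X_t)_{s\le t\le n'}$ is a Bessel process of dimension $0$.

(b) Let $s\le t\le n'$ and condition on $\RR_t$. Label each crossing from $\partial B_x(t+\Delta)$ to $\partial B_x(t)$ by the local time accumulated on $\partial B_x(t)$ before it. This gives a marked point process on $[0,X_t^2]$ in which points arrive at rate $1/(2\Delta)$. Given the past, each mark has the law of $\bW$ started at some random point of $\partial B_x(t+\Delta)$ and stopped on $\partial B_x(t)$.
\end{lemma}

\begin{proof}
Let $\beta$ be the linear Brownian motion obtained by time change from $a(\bW-x)$. Part (a) is the Ray--Knight theorem for $\beta$, together with additivity of squared Bessel processes \cite[Chapter XI]{RY}.

For (b), the excursions of $\beta$ above and below the level $n-t$ form independent Poisson processes. Those above, with the initial piece of $\beta$, determine $\RR_t$; condition on all of these. Those below of depth at least $\Delta$ arrive at rate $1/(2\Delta)$. At the end of a crossing $\beta$ starts afresh from level $n-t$, independently of the whole past of $\bW$. Hence the wait for the next label is exponential and independent of that past. Also, the later upper excursions carry no information about the crossing. The strong Markov property at the start of the crossing then identifies its law.
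\end{proof}

Let $\mathbf P_{s,y}$ be a law under which $Y$ is a standard Brownian motion started from $y$ at time $s$. The absolute continuity relation for Bessel processes \cite[Chapter XI]{RY} and the Cameron--Martin formula give, for nonnegative functionals $F$ of $(Y_{t'})_{s\le t'\le t}$,
\begin{equation}\label{girs}
\EE^\circ[Z_tF\mid\RR_s]=Z_s\,\mathbf E_{s,Y_s}[\chi_tF],\qquad
\chi_t=\exp\Big(-\frac38\int_s^t\frac{dt'}{(2t'-Y_{t'})^2}\Big)1_{\{Y_{t'}<2t'\text{ on }[s,t]\}}.
\end{equation}

\begin{lemma}\label{lem-chernoff}
In an $(x,r,s)$-system let $s\le t\le n'$, and let $A$ be a convex combination of the $\ell(y)$, $y\in B_x(t+2\Delta)$. Let $g$ bound the mean contribution to $A$ of one path, from any starting point, stopped on $\partial B_x(t)$. Then for $u>0$
\[
\PP^\circ(A\ge u^2\mid\RR_t)\le\exp\big(-(u-(1+n^{-5})X_t)_+^2/g\big).
\]
For $A=\ell(y)$ one can take $g=2(n-t)+C$.
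\end{lemma}

\begin{proof}
By \eqref{green}, a crossing from $\partial B_x(t+\Delta)$ contributes on average $2\Delta+O(n^{-10})$ to $A$. With $b=(1+n^{-5})X_t$, Lemma \ref{lem-RK}(b) and \eqref{kac} give $\EE^\circ[e^{\alpha A}\mid\RR_t]\le\exp(\alpha b^2/(1-\alpha g))$. If $0<b<u$, choose $1-\alpha g=b/u$. The other cases are trivial.
\end{proof}

We return to the path $\bW$ started at $0$. Let $r(s)=s-10\log s$, and let $N_x$ be the number of crossings from $\partial B_x(s)$ to $\partial B_x(r(s))$ before $\tau$. Let $\OO_x$ be generated by the pieces of $\bW$ that remain when these $N_x$ crossings are cut out, and by the $\xi_y$ with $y\notin Q_x$. An \emph{inner functional} at $(x,s)$ is a nonnegative function of $(X_t(x))_{t\ge s}$, $(\ell(y))_{y\in B_x(s+1)}$ and $(\xi_y)_{y\in Q_x}$.

\begin{lemma}\label{lem-dec}
Fix $\rho$. Let $s\le n'$ be large enough, let $x\in\XX_\rho$, and let $F$ be an inner functional at $(x,s)$.

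(a) $\EE F\le2\EE^\circ F$, for the system consisting of $\bW$ stopped at $\tau_x$.

(b) $\EE[F\mid\OO_x]=(1+O(s^{-9}))^{N_x}\,\EE^\circ F$, for the $(x,r(s),s)$-system started from the initial points of the $N_x$ crossings.

(c) Suppose that $F=0$ when $X_s>2s$, and that $\EE^\circ[F\mid\RR_s]\le\gamma$ for all systems. Then $\EE[F\mid\OO_x]\le2\gamma$, and $\EE[F\mid\OO_x]\le e^{-s^2}\gamma$ on $\{N_x>s^3\}$.
\end{lemma}

\begin{proof}
(a) Given the path up to $\tau$, the probability that it hits $\partial B_x(s)$ between $\tau$ and $\tau_x$ is at most $(d_0+\log(1/\rho)+1)/(d_0+s)\le1/2$. If it does not, $F$ has the same value at both times.

(b) Write $r=r(s)$. Given $\OO_x$, the crossings are independent, each conditioned on its endpoints. Split an unconditioned crossing at its first hit of $\partial B_x(s-1)$ after its last visit to $\partial B_x(s)$. Only the first part affects $F$. Given that part, the second is a path from a point of $\partial B_x(s-1)$ conditioned to hit $\partial B_x(r)$ before $\partial B_x(s)$, an event of probability $1/(s-r)$.

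By the gradient estimate for positive harmonic functions (for the walk, see \cite[Section 6.3]{LL}), the exit laws from $B_x(r)$ for two starting points in $B_x(s-2)$ agree up to a factor $1+O(e^{r-s})$. Subtracting the paths which return to $\partial B_x(s)$, we see that the conditioned exit law agrees with a fixed law up to a factor $1+O((s-r)e^{r-s})=1+O(s^{-9})$. Thus conditioning on the endpoint changes the law of the first part by such a factor.

(c) For $N_x\le s^3$ this follows from (b). In the system of (b), $X_s^2$ is a sum of $N_x$ independent exponential variables of mean $2(s-r)\ge1$. So $\PP^\circ(X_s\le2s)\le e^{4s^2}2^{-N_x}$, which covers $N_x>s^3$.
\end{proof}

\subsection{The first moment of a block}
Let
\begin{equation}\label{barr}
\BB^\pm_s=\{Y_t(x)\ge\pm\log^2t\text{ for all }s\le t\le n'\},\qquad K_s=[s^{1/4},s^{3/4}].
\end{equation}
The following Proposition is proved in Section \ref{sec-first}.

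\begin{proposition}\label{prop-block}
Let $x\in\XX$, and consider an $(x,r,s)$-system with $s\le n'$ large enough.

(a) $\PP^\circ(E_x\cap\BB^-_s\mid\RR_s)\le Cs^C\delta_n\,e^{2X_s-2s}$.

(b) If $s\le n^{1/4}$, then $\PP^\circ(E_x\cap\BB^-_s\mid\RR_s)\le C\delta_nZ_s\,((Y_s)_++\log^2s)$.

(c) If $s\le n^{1/4}$ and $Y_s\in K_s$, then for both signs
\[
\PP^\circ(E_x\cap\BB^\pm_s\mid\RR_s)=(1+o(1))\,\kappa_x\delta_nZ_sY_s/\sqrt2 ,
\]
where $o(1)\to0$ uniformly as $s\to\infty$.
\end{proposition}

From now on we let $n\to\infty$, then $s\to\infty$, then $\rho\to0$. For $x\in\XX_\rho$ put
\begin{equation}\label{Ilam}
I_x=1_{E_x\cap\BB^+_s}\,1_{\{Y_s\in K_s\}},\qquad
\lambda_x=\frac{\kappa_x\delta_n}{\sqrt2}\,Z_sY_s\,1_{\{Y_s\in K_s\}},
\end{equation}
and let $J=\sum_{x\in\XX_\rho}I_x$ and $\Lambda=\sum_{x\in\XX_\rho}\lambda_x$.

\section{Upper bounds}\label{sec-upper}

The next Lemma is proved in Section \ref{sec-cont}.

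\begin{lemma}\label{lem-barrier}
Let $\Omega^k$ be the event that, with local times taken up to $\tau^+$, we have $Y_t(x)\ge-\log^2t$ for all centers $|x|\le e^{n+d_0-1}$ and all $k\le t\le n'$. Then $\PP(\Omega^k)\ge1-Ce^{-c\log^2k}$, uniformly in $n$.
\end{lemma}

\begin{proposition}\label{prop-local}
Let $\mathcal A$ be the event that $E_x$ occurs for some $x\in\XX\setminus\XX_\rho$, or for some $x\in\XX_\rho$ with $I_x=0$. Then
$\lim_{\rho\to0}\varlimsup_{s\to\infty}\varlimsup_{n\to\infty}\PP(\mathcal A)=0$.
\end{proposition}

\begin{proof}
On $\Omega^k$ the barrier also holds for local times up to $\tau$ and up to $\tau_x$.

Let $x\in\XX\setminus\XX_\rho$ and $l=\max(k,2+\log(e^n/|x|))$. The path up to $\tau_x$ is an $(x,-d_0,l)$-system, and $E_x$ implies the same event for local times up to $\tau_x$. By Proposition \ref{prop-block}(a) and \eqref{expmom}, $\PP(E_x\cap\Omega^k)\le Cl^C\delta_n$. As $n\to\infty$, the sum over these $x$ is at most $C\int(k+|\log|u||)^C\,du$, taken over the closed $\rho$-neighborhood of $\partial D\cup\{0\}$. This tends to $0$ with $\rho$. Since $k$ is arbitrary, these centers can be ignored.

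Now fix $\rho$ and a large $k$, and let $x\in\XX_\rho$. By Lemma \ref{lem-dec}(a) at $(x,k)$,
\[
\PP(E_x\cap\Omega^k,\ I_x=0)\le2\PP^\circ(E_x\cap\BB^-_k,\ I_x=0).
\]
Parts (b) and (c) of Proposition \ref{prop-block} give $\PP^\circ(E_x\cap\BB^-_s,I_x=0\mid\RR_s)\le C\delta_nZ_sh_s(Y_s)$, where
\[
h_s(y)=s^{1/4}1_{\{y<s^{1/4}\}}+o(1)\,y\,1_{\{y\in K_s\}}+y\,1_{\{y>s^{3/4}\}}.
\]
Apply \eqref{girs} on $[k,s]$. This bounds our probability by
\[
C\delta_n\,\EE^\circ Z_k\sup_{-\log^2k\le y\le2k}\mathbf E_{k,y}\big[h_s(Y_s);\ Y_t\ge-\log^2t\text{ on }[k,s]\big].
\]
The supremum tends to $0$ as $s\to\infty$. Indeed, Lemma \ref{lem-ballot}(a) applies to the first two terms of $h_s$, and a Gaussian tail bound to the third. Sum over $x$, let $s\to\infty$, and then let $k\to\infty$.
\end{proof}

\section{Second moment estimates}\label{sec-second}

For $x\in\XX_\rho$ let $\NN_x=\{x'\in\XX_\rho:|x-x'|\le4e^{n-r(s)}\}$, and put
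\[
J_x=\sum_{x'\in\NN_x}I_{x'},\qquad \Lambda_x=\sum_{x'\in\NN_x}\lambda_{x'}.
\]

\begin{proposition}\label{prop-second}
For fixed $\rho$,
\[
\lim_{s\to\infty}\varlimsup_{n\to\infty}\sum_{x\in\XX_\rho}\EE\big[I_x(J_x-I_x+\Lambda_x)+\lambda_x(J_x+\Lambda_x)\big]=0 .
\]
\end{proposition}

We have $|\NN_x|\le Cs^{20}e^{-2s}/\delta_n$ and $\lambda_x\le C\delta_ns^2e^{2s-2s^{1/4}}$, so $\Lambda_x\le Cs^Ce^{-2s^{1/4}}$. By Lemma \ref{lem-dec}(a), Proposition \ref{prop-block}(a) and \eqref{expmom}, $\EE(J+\Lambda)\le Cs^C$. Since $\sum_x\lambda_xJ_x=\sum_xI_x\Lambda_x$, all terms involving $\lambda$ tend to $0$. It remains to bound the sum of $\EE I_xI_{x'}$ over distinct neighbors.

\subsection{Early branching and branching in the bulk}
Suppose that $|x-x'|>4e^{T+\Delta}$. Choose $t\in[s,n']$ with $4e^{n-r(t)}=|x-x'|$. Let $I^t_x\ge I_x$ be the indicator of $E_x\cap\BB^+_t$. The closures of $B_x(t)$ and $B_{x'}(r(t))$ are disjoint, so $I^t_x$ is measurable for $\OO_{x'}$, formed with $t$ in place of $s$. On $\BB^+_t$ we have $2X_t-2t\le2t-2\log^2t$. Proposition \ref{prop-block}(a) and parts (c) and (a) of Lemma \ref{lem-dec} therefore give
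\[
\EE[I^t_{x'}\mid\OO_{x'}]\le Ct^C\delta_ne^{2t-2\log^2t},\qquad \EE I^t_x\le Ct^C\delta_n .
\]
At most $Cj^{20}e^{-2j}/\delta_n^2$ pairs have $t\in[j,j+1]$. So these pairs contribute at most $C\sum_{j\ge s-1}j^Ce^{-2\log^2j}$, which tends to $0$.

\subsection{Late branching}
Suppose that $0<|x-x'|\le4e^{T+\Delta}$, and put $t=n'-4\Delta$. If $I_xI_{x'}=1$, then $Y_t(x)\ge\log^2t$, and there are $y\in Q_x\cap\LL$ and $y'\in Q_{x'}\cap\LL$ with
\[
A:=\tfrac12(\ell(y)+\ell(y'))\ge(\mm-C)^2 .
\]
Both points lie in $B_x(t+2\Delta)$, and $|y-y'|\ge e^{T-4\Delta-1}$. Every starting point is at least half this distance from one of them. So by \eqref{green} we may take $g=T+12\Delta+C$ in Lemma \ref{lem-chernoff}. Since $v_+^2/g\ge4v-4g$ for all $v$, and $\mm-X_t=2T+Y_t+O(\log n)$,
\[
\PP^\circ\big(A\ge(\mm-C)^2\mid\RR_t\big)\le n^Ce^{-4T-4Y_t}\qquad\text{on }\{Y_t\ge0\}.
\]
By \eqref{expmom}, $\EE^\circ[e^{-4Y_t};Y_t\ge\log^2t]\le n^Ce^{-2t-2\log^2t}$. There are at most $n^Ce^{2t}$ centers $x$, and at most $n^Ce^{4T}$ pairs $(y,y')$ for each. By Lemma \ref{lem-dec}(a) the total is at most $n^Ce^{-2\log^2t}\to0$. This proves Proposition \ref{prop-second}.\qed

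\section{Poisson approximation and proofs of the theorems}\label{sec-poisson}

We may assume that $|H|\le1$ and that $H$ is defined and Lipschitz on all bounded paths. We write $H$ for $H(\overline\bW)$.

\begin{lemma}\label{lem-stein}
For fixed $\rho$, $\ \lim_{s\to\infty}\varlimsup_{n\to\infty}\big|\EE[He^{-\Lambda}]-\EE[H;J=0]\big|=0$.
\end{lemma}

\begin{proof}
Differentiating $\EE[H\alpha^Je^{-\alpha\Lambda}]$ in $\alpha$, we find that the difference equals
\begin{equation}\label{stein}
\int_0^1\sum_{x\in\XX_\rho}\EE\big[H\,(I_x\alpha^{J-1}-\lambda_x\alpha^J)\,e^{-\alpha\Lambda}\big]\,d\alpha .
\end{equation}
We will use the pointwise bounds $\int_0^1J\alpha^{J-1}d\alpha\le1$ and $\int_0^1\Lambda e^{-\alpha\Lambda}d\alpha\le1$.

Let $H_x$ be the value of $H$ on the rescaled path with the $N_x$ crossings cut out. It is $\OO_x$-measurable. Replacing $H$ by $H_x$ in the $x$-th term changes \eqref{stein} by at most $2\EE\max_x|H-H_x|$. The cut path is a time change of $\overline\bW$, with a time shift no larger than the rescaled time spent in the closure of $B_x(r(s))$ before $\tau$. The maximum of this shift over $x$ tends to $0$ in probability, by the invariance principle and because the occupation measure of $W$ has no atoms. So this error tends to $0$.

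Next let $V_x=\alpha^{J-J_x}e^{-\alpha(\Lambda-\Lambda_x)}$. It is $\OO_x$-measurable, because for $x'\notin\NN_x$ the closures of $B_{x'}(s)$ and $B_x(r(s))$ are disjoint. We have
\[
|I_x\alpha^{J-1}e^{-\alpha\Lambda}-I_xV_x|\le I_x(J_x-I_x+\Lambda_x),\qquad
|\lambda_x\alpha^Je^{-\alpha\Lambda}-\lambda_xV_x|\le\lambda_x(J_x+\Lambda_x).
\]
By Proposition \ref{prop-second} it remains to bound $\int_0^1\sum_x|\EE[H_xV_x(I_x-\lambda_x)]|\,d\alpha$.

Proposition \ref{prop-block}(c) says that $\EE^\circ[I_x\mid\RR_s]=(1+o(1))\lambda_x$. So by Lemma \ref{lem-dec}(b),
\[
\EE[I_x\mid\OO_x]=(1+o(1))\,\EE[\lambda_x\mid\OO_x]\qquad\text{on }\{N_x\le s^3\}.
\]
On $\{N_x>s^3\}$ both conditional expectations are at most $\delta_ne^{-s^2/2}$, by Lemma \ref{lem-dec}(c). The remaining quantity is therefore at most
\[
o(1)\,\EE\int_0^1\sum_x\lambda_xV_x\,d\alpha+Ce^{-s^2/2}
\le o(1)\Big(1+\sum_x\EE[\lambda_x(J_x+\Lambda_x)]\Big)+Ce^{-s^2/2},
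\]
which tends to $0$.
\end{proof}

\begin{lemma}\label{lem-int}
$\lim_{s\to\infty}\lim_{n\to\infty}\EE[He^{-\Lambda}]=\EE\big[H(W)\exp\big(-\sum_i\kappa_i\MM(R_i\cap D^\rho)\big)\big]$.
\end{lemma}

\begin{proof}
Fix $s$, and couple the paths so that $\overline\bW\to W$ almost surely. Fix $u\in D^\rho$ and let $x_n$ be the point of $p\Z^2$ nearest to $e^nu$. Let $N^\eta$ count the crossings from $\partial B_{x_n}(s+\eta)$ to $\partial B_{x_n}(s)$ before $\tau$. By Tanaka's formula, $X_s(x_n)^2-2\eta N^\eta$ is within $C\eta$ of the value at $\tau$ of a martingale. The bracket of this martingale is at most four times the time that the linear Brownian motion of Lemma \ref{lem-RK} spends in an interval of length $\eta$. Hence
\[
\EE\big(X_s(x_n)^2-2\eta N^\eta\big)^2\le C_s\eta,
\]
uniformly in $n$, and the same holds for $W$. For fixed $\eta$, $N^\eta$ converges almost surely to the corresponding count for $W$, because $W$ crosses a circle as soon as it hits it. So $X_s(x_n)\to X_s(u)$ in probability. The law of $X_s(u)$ has no atom except at $0$, by Lemma \ref{lem-dec}(a). By bounded convergence, $\Lambda\to\sum_i\kappa_i\MM'_s(R_i\cap D^\rho)$ in probability, where
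\[
\MM'_s(du)=2^{-1/2}Z_s(u)Y_s(u)1_{\{Y_s(u)\in K_s\}}\,du .
\]

Now let $s\to\infty$. Where $Y_s\in K_s$, the density of $\MM'_s$ is $1+o(1)$ times that of the first measure in \eqref{jego}. The rest of that measure is negligible, for the following reasons.
\begin{itemize}
\item The part where $|Y_s|\le s^{1/4}$ has total variation at most $s^{-1/4}\int se^{2X_s-2s}du$, which tends to $0$ by \eqref{jego}.
\item By Lemma \ref{lem-barrier}, with high probability $Y_s\ge-s^{1/4}$ everywhere.
\item By \eqref{expmom}, the part where $Y_s>s^{3/4}$ has mean tending to $0$.
\end{itemize}
Hence $\MM'_s\to\MM$ weakly in probability. The boundary of $R_i\cap D^\rho$ carries no $\MM$-mass, so the Lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Splitting $H$ into positive and negative parts, we may take $H\ge0$. The event in the Theorem is contained in $\{J=0\}$. Conversely, by Lemma \ref{lem-net} and Proposition \ref{prop-local} it contains $\{J=0\}$, up to an event whose probability vanishes in our order of limits. In model B this converse requires forming $J$ with the $z_i$ lowered by an arbitrarily small constant, which is harmless since $\kappa_i$ is continuous in $z_i$. Apply Lemmas \ref{lem-stein} and \ref{lem-int}, and let $\rho\to0$, using $\MM(\{0\})=0$.
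\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-BM}]
Use Theorem \ref{thm-main} with $H=1$, bounding $\sqrt{2\pi}f$ above and below by functions that are constant on small rectangles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-RW}]
Let $g(u,h)=\sum_{i,j}b_{ij}1_{R_i}(u)1_{\{h>h_j\}}$ be a finite sum with all $b_{ij}>0$, and write $g_i(h)$ for its value when $u\in R_i$. Choose the $i$-th threshold law so that $\PP(\xi\ge h)=e^{-g_i(h)}$. Given the path, the event in Theorem \ref{thm-main} then has probability $\exp(-\int g\,d\eta_N)$. Also, for fixed $\omega$,
\begin{align*}
\EE\,e^{2\max_y(\omega(y)-\xi^i_y)}&=\int2e^{-2h}\,\PP\big(h+\omega(y)>\xi^i_y\text{ for some }y\big)\,dh\\
&=\int2e^{-2h}\big(1-e^{-\sum_yg_i(h+\omega(y))}\big)\,dh .
\end{align*}
So $\exp(-\sum_i\kappa_i\MM(R_i))$ is the Laplace functional at $g$ of the stated limit, given $W$. Hence the counts $\eta_N(R_i\times(h_j,\infty])$ converge in law, jointly with the path. This implies vague convergence, and the last two assertions follow.
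\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ET}]
Let $\MM^b$ and $\theta_b$ correspond to the disc of radius $b$. For $b<b'$ let $K=W[\theta_b,\theta_{b'}]$. By \eqref{jego}, each measure is carried by its path, and $\MM^b=\MM^{b'}$ off $K$. Also $\MM^b(K)=0$, by the strong Markov property at $\theta_b$ and because points are polar. It follows that $\mathcal Z$ is well defined and finite. It is positive because $\mathcal Z\ge\MM^b(\mathbb R^2)$ when $\theta_b<1$.

Take $N=\sqrt{k/2}$, so that $\mm=\log k-\log\log k+o(1)$. Let $D$ be the disc of radius $b$, and work on the event that the walk leaves $ND$ after step $k$. Its probability is close to $1$ for large $b$. Let $K_N$ be the rescaled trace of the walk from step $k$ to the exit. Let $\mathcal A_\delta$ be the event that $\eta_N$ has no point above height $z$ at distance more than $\delta$ from $K_N$. By Theorem \ref{thm-RW}, as $N\to\infty$ and then $\delta\to0$, its probability tends to $\EE[\exp(-c_S\mathcal Ze^{-2z});\theta_b>1]$.

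If $\sqrt{\pi L^*_k}\le\mm+z$, then $\mathcal A_\delta$ occurs. Suppose that $\mathcal A_\delta$ occurs but $\sqrt{\pi L^*_k}>\mm+z$. Let $y^*$ be the lexicographically first most visited site at step $k$. It gives a point of $\eta_N$ above height $z$, so $y^*/N$ is within $\delta$ of $K_N$. Fix $\delta'>\delta$.

The case $|y^*-S_k|\le\delta'N$ forces $\eta_N$ to have a point above height $z$ within $\delta'$ of $S_k/N$. By Theorem \ref{thm-RW}, and since $\MM$ has no atoms, the limiting probability of this is small for small $\delta'$. In the other case, the Markov property at step $k$ bounds the probability by $\log(2b/\delta')/\log(2b/\delta)+o(1)$. Let $\delta\to0$, then $\delta'\to0$, then $b\to\infty$.
\end{proof}

\section{First moment estimate}\label{sec-first}

\subsection{A Gaussian field}\label{sec-field}
In model B let $\Gamma$ be $\log|\cdot|$ convolved twice with the uniform law on the unit disc. In model S let $\Gamma=a+\frac\pi41_{\{0\}}$ on $\Z^2$. In both cases $\Gamma(y)=\log|y|+o(1)$ at infinity. Moreover, $-\Gamma(y-z)$ is positive semidefinite on compactly supported signed measures of total mass $0$. This is classical in model B. In model S it follows from
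\[
\Gamma(y)-\Gamma(0)=\frac\pi2\int_{[-\pi,\pi]^2}(1-\cos k\cdot y)\Big(\frac1{1-\frac12(\cos k_1+\cos k_2)}-\frac12\Big)\frac{dk}{(2\pi)^2}.
\]
Let $\psi$ be the centered Gaussian field with this covariance. It is defined up to an additive constant, on $\mathbb R^2$ in model B and on $\Z^2$ in model S. In model B, $\Gamma$ is even and has bounded second derivatives. So $\operatorname{Var}(\psi(y)-\psi(z))\le C|y-z|^2$, and we take $\psi$ continuous.

For large real $j$ there is a probability measure $\nu_j$, carried by $\{||y|-e^j|\le2\}$, such that
\begin{equation}\label{nu}
\Gamma*\nu_j(y)=j\ \text{ for }|y|\le e^j/2,\qquad \Gamma*\nu_j(y)=\max(\log|y|,j)+O(e^{-j})\ \text{ for all }y .
\end{equation}
In model B take the uniform law on the circle of radius $e^j$. In model S take the discrete Laplacian of the subharmonic function $\max(a,j)$, normalized to have mass $1$. Then $a*\nu_j=\max(a,j)$, since the difference is harmonic and vanishes at infinity, and the atoms of $\nu_j$ are $O(e^{-j})$.

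Put $\phi_j(y)=\psi(y)-\int\psi\,d\nu_j$. By \eqref{nu}, for a constant $\varepsilon_j=O(e^{-j})$,
\begin{equation}\label{cov}
\Cov(\phi_j(y),\phi_j(z))=j+\varepsilon_j-\Gamma(y-z),\qquad |y|,|z|\le e^j/2 .
\end{equation}
Fix $i$, let $\kappa=\kappa_i$, and let the thresholds $\xi_y$ all be of the $i$-th kind, independent of $\psi$. Set
\[
M=\sup_{y\in Q}\phi_T(y),\qquad M^\xi=\sup_{y\in Q}(\phi_T(y)-\xi_y).
\]
The next Proposition is proved in Section \ref{sec-gauss}.

\begin{proposition}\label{prop-gauss}
As $n\to\infty$,
\begin{gather*}
\EE\big[(M-2T)_+e^{2M^\xi}\big]=(\sqrt{2\pi}\,\kappa+o(1))\,e^{2T}|Q|,\\
\EE e^{2M}\le CT^{-1/8}e^{2T}|Q|,\qquad \EE[Me^{2M};M>5T/2]\le e^{-cT}e^{2T}|Q| .
\end{gather*}
\end{proposition}

\subsection{Gaussian approximation in a block}
Let $\Theta=M^\xi-2T+\log n$.

\begin{lemma}\label{lem-lind}
In an $(x,r,s)$-system, uniformly on $\{Y_{n'}=v\}$ with $|v|\le T$,
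\[
(1-o(1))\PP(\Theta>v+C/T)-e^{-T^2/3}\le\PP^\circ(E_x\mid\RR_{n'})\le(1+o(1))\PP(\Theta>v-C/T)+e^{-T^2/3}.
\]
\end{lemma}

\begin{proof}
Translate $x$ to $0$, condition on $\RR_{n'}$ and on the thresholds, and discard the points with $\xi_y=\infty$. Let $b=X_{n'}\sim2n$. The index set $Q\cap\LL$ has at most $e^{3T}$ points. Let $\mathbf v$ be the vector of local times $\ell(y)$ on this set produced by one crossing from $w\in\partial B_0(n'+\Delta)$ to $\partial B_0(n')$. We claim that, uniformly in $w$,
\begin{equation}\label{mom}
\EE_w\mathbf v(y)=2\Delta+O(n^{-10}),\qquad \EE_w\mathbf v(y)\mathbf v(z)=8\Delta\,(T-\Gamma(y-z))+O(Tn^{-10}).
\end{equation}
The first formula is \eqref{green}. In the same way, the mean of $\mathbf v(z)$ from a point $y'$ within distance $1$ of $Q$ is $2T-2\bar a(y'-z)+O(n^{-10})$. In model B the mean occupation density from $w$ at such points is $\Delta/\pi+O(n^{-10})$, so Kac's formula gives the second claim. In model S it gives $2\cdot2\Delta\,(2T-2a(y-z))-2\pi\Delta1_{\{y=z\}}$, up to the stated error. The last term appears because a visit is paired with itself only once. This proves \eqref{mom}.

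Let $\beta=T^3/n$. By \eqref{kac}, $\PP_w(\|\mathbf v\|_\infty>t)\le2e^{3T-t/(5T)}$, so
\begin{equation}\label{third}
\EE_w\big[\|\mathbf v\|_\infty^3e^{\beta\|\mathbf v\|_\infty}\big]\le CT^6 .
\end{equation}

For real numbers $u_y$, let $F=\Pi/(1+\Pi)$ with $\Pi(\zeta)=\sum_ye^{\beta(\zeta_y-u_y)}$. For $0\le t\le1$ put
\[
F_t(\zeta)=\EE F\big(\zeta+(1-t)b^2+2b\sqrt{1-t}\,\phi_T\big).
\]
For $j\le3$, the absolute values of the partial derivatives of $F$ of order $j$ sum to at most $C\beta^jF$. Also $F(\zeta+\mathbf v)\le e^{\beta\|\mathbf v\|_\infty}F(\zeta)$. The functions $F_t$ inherit both properties, and
\[
\partial_tF_t=-b^2\sum_y\partial_yF_t-2b^2\sum_{y,z}\Cov(\phi_T(y),\phi_T(z))\,\partial_y\partial_zF_t .
\]

Let $\Sigma_t$ be the sum of the vectors $\mathbf v$ over the crossings with label at most $tb^2$. Then $\Sigma_0=0$ and $\Sigma_1=\ell$. By Lemma \ref{lem-RK}(b), $\Sigma_t$ jumps at rate $b^2/(2\Delta)$, and its jumps satisfy \eqref{mom} and \eqref{third} given the past. Expand $F_t(\Sigma_t+\mathbf v)-F_t(\Sigma_t)$ to second order. By \eqref{cov} and \eqref{mom} the main terms cancel $\partial_tF_t$. Therefore
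\[
\Big|\frac d{dt}\EE F_t(\Sigma_t)\Big|\le Cn^2\big(\beta n^{-10}+\beta^2Tn^{-10}+\beta^3T^6\big)\EE F_t(\Sigma_t)\le Cn^{-1/4}\,\EE F_t(\Sigma_t).
\]
Hence $\EE F(\ell)=(1+o(1))\,\EE F(b^2+2b\phi_T)$.

Now $F(\zeta)\ge1-e^{-T^2}$ if $\max_y(\zeta_y-u_y)\ge n/T$, and $F(\zeta)\le e^{3T-T^2}$ if $\max_y(\zeta_y-u_y)\le-n/T$. Take $u_y=(\mm+\xi_y)^2\pm n/T$, and note that
\[
\frac{(\mm+\xi_y)^2-b^2+O(n/T)}{2b}=2T+v-\log n+\xi_y+O(1/T).
\]
This gives the Lemma with the supremum in $M^\xi$ taken over $Q\cap\LL$. In model B, by the Borell--TIS inequality, $\phi_T$ oscillates by less than $1/T$ on every cell of $\LL$ in $Q$, except with probability at most $e^{-n}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-block}}
First let $s\ge n^{1/4}$. We may assume that $X_s\le3n$. Apply Lemma \ref{lem-chernoff} with $t=s$ to each $y\in Q_x\cap\LL$, using $v_+^2/g\ge2v-g$. This gives $\PP^\circ(E_x\mid\RR_s)\le Cn^8\delta_ne^{2X_s-2s}$, which is (a). For $s\le n^{1/4}$, (a) follows from (b).

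So let $s\le n^{1/4}$, and write $y=Y_s$. Let $f^\pm$ be the densities of Lemma \ref{lem-ballot}(b). If $\pi(v)$ is a function such that $\pi(Y_{n'})$ bounds $\PP^\circ(E_x\mid\RR_{n'})$ from above or from below, and $\pi(2n')=0$, then by \eqref{girs}
\begin{equation}\label{integral}
Z_s\,e^{-2n'}\int_{-\log^2n}^{2n'}(2n'-v)^{-1/2}e^{2v}\,\pi(v)f^\pm(v)\,dv
\end{equation}
bounds $\PP^\circ(E_x\cap\BB^\pm_s\mid\RR_s)$ in the same direction.

For $v>T$, Lemma \ref{lem-chernoff} with $t=n'$ and a union bound allow us to take
\[
\pi(v)=n^Ce^{2T}\exp\Big(-\frac{(2T+v-2\log n)^2}{2T+C}\Big)\le n^Ce^{-2v}e^{-cv^2/T}.
\]
Since $e^{-2n'}\le n^C\delta_n$, this range contributes $o(1)\,\delta_nZ_s(y_++\log^2s)$. For $v\le T$ we use Lemma \ref{lem-lind}. Its additive errors contribute even less.

Put $\mathcal S=n^2e^{-2T}|Q|$. The function $M^\xi-M$ is bounded above, so $|M^\xi-M|e^{2(M^\xi-M)}$ is bounded. Thus Proposition \ref{prop-gauss} gives
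\[
\EE e^{2\Theta}\le CT^{-1/8}\mathcal S,\qquad
\EE[\Theta_+e^{2\Theta}]=(\sqrt{2\pi}\kappa+o(1))\mathcal S,\qquad
\EE[\Theta e^{2\Theta};\Theta>T-1]=o(\mathcal S).
\]
By Fubini's theorem, and since $T^{-1/8}\log^3n\to0$,
\begin{gather*}
\int_{-\log^2n}^{\log^3n}(v_++\log^2n)\,e^{2v}\,\PP(\Theta>v-C/T)\,dv=o(\mathcal S),\\
\int_{\log^3n}^Tv\,e^{2v}\,\PP(\Theta>v\pm C/T)\,dv=\big(\tfrac12\sqrt{2\pi}\,\kappa+o(1)\big)\mathcal S .
\end{gather*}
Inserting the upper bound of Lemma \ref{lem-ballot}(b) into \eqref{integral} proves (b). For $y\in K_s$, the asymptotics in that Lemma show that \eqref{integral} is $1+o(1)$ times
\[
Z_s\,e^{-2n'}(2n)^{-1/2}\cdot\sqrt{2/\pi}\,n^{-3/2}y\cdot\tfrac12\sqrt{2\pi}\,\kappa\,n^2e^{-2T}|Q|=\kappa\,|Q|e^{-2n}Z_s\,y/\sqrt2 .
\]
This proves (c).\qed

\section{The Gaussian field seen from its maximum}\label{sec-gauss}

Here we construct $c_B,c_S,\DD$ and prove Proposition \ref{prop-gauss}. Let $\square=[0,1)^2$ in model B and $\square=\{0\}$ in model S. For $x\in\Z^2$ define
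\[
\omega(y)=\psi(y)-\psi(0)-2(\Gamma(y)-\Gamma(0)),\qquad \omega^*(x)=\sup_{x+\square}\omega,\qquad U=\omega^*(0),\qquad G_j=\phi_j(0).
\]
The variable $U\ge0$ has Gaussian tails, and $U=0$ in model S.

We use the following consequence of \eqref{cov} and the Cameron--Martin formula. Let $x$ and $x+y$ range over the disc of radius $e^j/4$, with $x$ fixed. Under the probability measure tilted by $e^{2\phi_j(x)}$,
\begin{equation}\label{tilt}
\big(\phi_j(x),\ (\phi_j(x+y)-\phi_j(x))_y\big)\ \text{ has the law of }\ \big(G_j+2(j+\varepsilon_j-\Gamma(0)),\ (\omega(y))_y\big).
\end{equation}
The normalizing constant is $e^{2(j+\varepsilon_j-\Gamma(0))}$.

For large integers $r$, let $\FF_r$ be generated by the thresholds and by $\omega(y)$, $|y|\le e^{r-1}$. By \eqref{nu},
\begin{gather}
G_j-G_r\text{ is independent of }\FF_r\text{ for all real }j\ge r,\label{indep}\\
\Cov(G_i,G_j)=\min(i,j)-\Gamma(0)+O(e^{-\min(i,j)}).\label{Gcov}
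\end{gather}
Let $M_r=\max\{\omega^*(x):e^{r-3}<|x|\le e^{r-2}\}$.

\begin{lemma}\label{lem-annulus}
$\PP(|M_r+G_r|>\log^2r)\le Ce^{-c\log^2r}$.
\end{lemma}

\begin{proof}
Up to $O(1)$, $M_r+G_r$ is the supremum of $\phi_r-2r$ over the cells $x+\square$ of the annulus. By \eqref{tilt}, $\EE\sup_{x+\square}e^{2\phi_r}\le Ce^{2r}$. There are at most $Ce^{2r}$ cells, so $\EE e^{2(M_r+G_r)}\le C$. This gives the upper tail.

For the lower tail we use \cite[Theorem 1.2]{DiRZ} in the following form. If centered Gaussian fields on lattice squares of side $k$ have covariance $\log k-\log\max(|y-z|,1)+O(1)$, uniformly, then their maxima minus $2\log k-\frac34\log\log k$ are tight. We amplify this by a comparison of the kind used in \cite[Section 2]{DiRZ}.

Let $h=\frac1{10}\log^2r$ and $j=r-h$. Place $ce^{2h}$ lattice squares of side $\lfloor e^j/4\rfloor$ in the annulus, at mutual distances at least $e^{j+1}$. Put an independent translated copy of $\phi_j$ on each, and add to all of them one independent centered Gaussian variable of variance $h+\varepsilon_r-\varepsilon_j$. By \eqref{cov}, this field has the same variances as $\phi_r$, and its covariances are at least as large. For large $r$, each copy exceeds $2j-\log j$ somewhere with probability at least $1/2$. By Slepian's inequality, the probability that $\phi_r$ stays below $2r-4h$ on these squares is at most $2^{-ce^{2h}}+e^{-ch}$.
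\end{proof}

The next Lemma is a form of optional stopping. It rests on the fact that when the annulus of index $r$ first competes with the origin, $G_r$ is close to $0$.

\begin{lemma}\label{lem-stop}
Let $r_0$ be large and $0\le t\le\log r_0$. Let $H_r\in\FF_r$, $r\ge r_0$, satisfy $H_{r_0}\subset\{M_{r_0}\le U\}\cup\{G_{r_0-2}\ge0\}$ and
\[
H_{r-1}\cap\{M_r<-t\}\subset H_r\subset H_{r-1}\cap\{M_r\le U\},\qquad r>r_0 .
\]
Then $\PP(H_r)\le Cr^{-1/4}$ for $r\ge r_0^2$. For $\FF_{r_0}$-measurable $F$ with $|F|\le e^{2U}$, and all $r\ge r_0$,
\begin{equation}\label{stop}
\big|\EE[FG_r;H_r]-\EE[FG_{r_0};H_{r_0}]\big|\le C\,\PP(H_{r_0})^{1/2}\log^2r_0+Cr_0^{-1/8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_r$ be the event that each of
\[
U,\quad|M_r+G_r|,\quad|M_{r-1}+G_{r-1}|,\quad|G_r-G_{r-1}|,\quad|G_r-G_{r-3}|
\]
is at most $\log^2r$. By Lemma \ref{lem-annulus} and \eqref{Gcov}, $\PP(\Omega_r^c)\le Ce^{-c\log^2r}$. For $r>r_0$ the hypotheses give
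\begin{equation}\label{Gbd}
G_r\ge-3\log^2r\ \text{ on }\Omega_r\cap H_{r-1},\qquad G_r\le2\log^2r\ \text{ on }\Omega_r\cap H_{r-1}\setminus H_r .
\end{equation}

Let $r\ge r_0^2$. Outside an event of probability $O(1/r)$, $H_r$ implies that $G_j\ge-3\log^2r$ for all integers $\sqrt r<j\le r$. By \eqref{Gcov}, the law of this vector is within $Cr^Ce^{-\sqrt r}$ in total variation of that of a Gaussian random walk with unit variance steps, whose first value has variance $\sqrt r+O(1)$. Such a walk stays above $-3\log^2r$ on this range with probability at most $C(r^{1/4}+\log^2r)r^{-1/2}$. This is the first claim.

By \eqref{indep},
\[
\EE[FG_r;H_r]-\EE[FG_{r-1};H_{r-1}]=-\EE[FG_r;H_{r-1}\setminus H_r].
\]
By \eqref{Gbd}, the right side is at most $3\log^2r\;\EE[e^{2U};H_{r-1}\setminus H_r]+Ce^{-c\log^2r}$ in absolute value. Sum over each range $r_0^{2^i}<r\le r_0^{2^{i+1}}$, $i\ge0$, using $\EE[e^{2U};H_r]\le C\PP(H_r)^{1/2}$. The range $i=0$ gives the first term in \eqref{stop}. By the first claim, the others give the second.
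\end{proof}

\subsection{The constant and the cluster law}
For finite $V\subset\Z^2$ containing $0$, let $A_V$ be the event that $0$ is the lexicographically first maximizer of $\omega^*$ on $V$. Write $A_r$ for $A_V$ with $V=\{|x|\le e^{r-2}\}$. Lemma \ref{lem-stop} applies to $H_r=A_r$, with $t=0$ and any large $r_0$. So $\PP(A_r)\le Cr^{-1/4}$, and the right side of \eqref{stop} is then at most $Cr_0^{-1/9}$. Hence the limit
\[
\QQ(F)=\lim_{r\to\infty}\EE[Fe^{2U}G_r;A_r]
\]
exists, uniformly over $\FF_{r_0}$-measurable $F$ with $|F|\le1$. By \eqref{Gbd} and \eqref{indep},
\begin{equation}\label{neg}
\EE[e^{2U}(G_j)_-;A_r]\le Cr^{-1/9}\qquad\text{for }r\le j\le r+\log^2r .
\end{equation}
Thus $\QQ$ is a finite positive measure on each $\FF_{r_0}$, and these measures are consistent. We define
\begin{equation}\label{const}
c_B\ \text{ or }\ c_S=\frac{e^{-2\Gamma(0)}}{\sqrt{2\pi}}\,\QQ(1),
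\end{equation}
according to the model. We show below that $\QQ(1)>0$.

In model S, Kolmogorov's extension theorem makes $\QQ/\QQ(1)$ a probability law. Under it the thresholds keep their law and are independent of $\omega$. We let $\DD$ be the law of $\omega$. Clearly $\omega(0)=0$ and $\omega\le0$ under $\DD$. For $0<t\le\log r_0$ let
\[
H^t_r=A_{r_0}\cap\{M_j<-t\text{ for }r_0<j\le r\}\subset A_r .
\]
Apply \eqref{stop} to both $A_r$ and $H^t_r$, which agree at $r=r_0$, and use \eqref{neg}. For $r_0\le r\le r'\le j\le r+\log^2r$ we get
\begin{equation}\label{cluster}
\EE[(G_j)_+;A_r\setminus H^t_{r'}]\le\EE[G_r;A_r]+Cr^{-1/9}-\EE[G_{r'};H^t_{r'}]\le Cr_0^{-1/9}.
\end{equation}
Hence $\QQ(\omega(y)\ge-t\text{ for some }|y|>e^{r_0-2})\le Cr_0^{-1/9}$. So $\omega(y)\to-\infty$ under $\DD$.

\subsection{Proof of Proposition \ref{prop-gauss}}
Decompose according to the first cell $x+\square$ of $Q$ in which $\phi_T$ has supremum $M$, and apply \eqref{tilt}. This gives
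\begin{equation}\label{decomp}
\EE[(M-2T)_+e^{2M^\xi}]=e^{2(T+\varepsilon_T-\Gamma(0))}\sum_{x\in Q\cap\Z^2}\EE\big[(G_T+U+O(1))_+\,e^{2U}F_{V_x};A_{V_x}\big].
\end{equation}
Here $V_x=(Q-x)\cap\Z^2$ and $F_V=\exp(2\max_{y\in V}(\omega^*(y)-\xi_y)-2U)$, which is bounded on $A_V$.

Let $r_1=\lfloor T-4\Delta\rfloor$ and $r_2=\lfloor T\rfloor$. For all $x$ except a fraction $O(n^{-10})$ near the boundary of $Q$,
\[
A_{r_2}\subset A_{V_x}\subset A_{r_1}.
\]
Each exceptional term is $O(\sqrt T)$, so together they are negligible. The same decomposition gives
\[
\EE e^{2M}\le Ce^{2T}|Q|\big(\PP(A_{r_1})^{1/2}+n^{-10}\big),
\]
which is the second claim. It also gives the third, by the Gaussian tails of $G_T$ and $U$.

In \eqref{decomp} we may drop $U+O(1)$ inside the positive part, because $\PP(A_{r_1})\to0$. For bounded, nonnegative, $\FF_{r_0}$-measurable $F$, \eqref{indep} and \eqref{neg} show that
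\[
\EE[(G_T)_+e^{2U}F;A_{r_i}]\to\QQ(F),\qquad i=1,2 .
\]
In model B, $F_V=e^{-2z_i}$ on $A_V$, and the first claim follows. In model S, $F_{V_x}$ differs on $H^t_{r_2}$ by at most $Ce^{-2t}$ from the same expression with the maximum restricted to $|y|\le e^{r_0-2}$. By \eqref{cluster}, the complement of $H^t_{r_2}$ contributes at most $Cr_0^{-1/9}$. Let $n$, then $r_0$, then $t$ tend to infinity. The terms in \eqref{decomp} converge to $\QQ(e^{2\max_y(\omega(y)-\xi_y)})$, which gives the first claim.

It remains to show that $\QQ(1)>0$. Let $H_r=\{G_{r_0-2}\ge0\}\cap\{M_j<0\text{ for }r_0<j\le r\}$. By \eqref{Gcov}, $\EE[G_{r_0};H_{r_0}]\ge c\sqrt{r_0}$. So by \eqref{stop} we can fix $r_0$ such that $\EE[G_r;H_r]\ge1$ for all $r\ge r_0$.

Call $x\in Q\cap\Z^2$ dominant if $\phi_T(x)>\phi_T(x')$ for all $x'\in Q\cap\Z^2$ with $|x'-x|>e^{r_0-2}$. Any two dominant points are within $e^{r_0-2}$ of each other, so there are at most $Ce^{2r_0}$ of them. By \eqref{tilt},
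\begin{align*}
Ce^{2r_0}\,\EE[(M-2T)_+e^{2M}]&\ge\sum_x\EE\big[(\phi_T(x)-2T)_+e^{2\phi_T(x)};x\text{ dominant}\big]\\
&\ge c\,e^{2T}|Q|\,\EE[G_T-C;H_{r_2}].
\end{align*}
The last expectation is at least $1-o(1)$, by \eqref{indep} and because $\PP(H_{r_2})\to0$. On the other hand, \eqref{decomp} with $\xi=0$ shows that $\EE[(M-2T)_+e^{2M}]=(e^{-2\Gamma(0)}\QQ(1)+o(1))e^{2T}|Q|$. Hence $\QQ(1)>0$.\qed

\section{Continuity estimates}\label{sec-cont}

\begin{proof}[Proof of Lemma \ref{lem-barrier}]
Local times are taken up to $\tau^+$. Fix a large integer $j\le n'$. On the pairs $(x,t)$ with $t\in[j,j+1]$ use the metric $d=|t-t'|+e^{j-n}|x-x'|$. For two pairs at small distance $d$, the functions $\max(a(\cdot-x),n-t)$ and $\max(a(\cdot-x'),n-t')$ differ by at most $Cd$.

Let $A_u$ be the difference of the two local times at time $u\le\tau^+$. By \eqref{green}, $|\EE_wA_{\tau^+}|\le Cd$ for every $w$. The total variation of $A$ has mean at most $Cj$. Hence
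\[
\EE_wA_{\tau^+}^2=2\,\EE_w\int_0^{\tau^+}\EE_{\bW_u}[A_{\tau^+}]\,dA_u\le Cdj .
\]
Doob's inequality for the martingale $A_u+\EE_{\bW_u}[A_{\tau^+}]$ gives $\EE_w\sup_uA_u^2\le Cdj$. So $\sup_u|A_u|$ exceeds $C\sqrt{dj}$ with probability at most $1/e$, from any starting point. Since $A$ is continuous, the strong Markov property gives, for integers $m\ge1$,
\begin{equation}\label{incr}
\PP\big(|X_t(x)^2-X_{t'}(x')^2|>Cm\sqrt{dj}\,\big)\le e^{-m}.
\end{equation}
In particular the local times have a continuous version.

For $i\ge0$ take a $j^{-6}2^{-i}$-net of the pairs $(x,t)$, with at most $Ce^{2j}j^{18}8^i$ points. Link each point of the net $i+1$ to a nearest point of the net $i$, and apply \eqref{incr} to these links with $m=3(i+j)$. Except with probability $Ce^{-j/2}$, every $X_t(x)^2$ is then within
\[
C\sum_{i\ge0}(i+j)\sqrt{j^{-5}2^{-i}}\le1
\]
of its value at some point of the net $0$. By \eqref{tail}, the probability that $X>2j+\log^2j-1$ at some point of that net is at most $Cj^Ce^{-2\log^2j}$. Summing over $j\ge\lfloor k\rfloor$ completes the proof.
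\end{proof}

\section{Appendix: Barrier estimates}

Under $\mathbf P=\mathbf P_{s,y}$, let $\sigma=\sigma^\pm$ be the first time $t\ge s$ at which $Y_t<\pm\log^2t$.

\begin{lemma}\label{lem-ballot}
Let $s$ be large and $-\log^2s\le y\le2s$.

(a) For $t\ge2s$,
\[
\mathbf P(\sigma>t)\le C(y_++\log^2t)\,t^{-1/2},\qquad \mathbf E[|Y_t|;\sigma>t]\le C(y_++\log^2s).
\]

(b) Let $s\le n^{1/4}$ and $f^\pm(v)\,dv=\mathbf E[\chi_{n'};\sigma^\pm>n',Y_{n'}\in dv]$. Then
\[
f^\pm(v)\le Cn^{-3/2}(y_++\log^2s)(v_++\log^2n).
\]
Uniformly for $y\in K_s$ and $\log^3n\le v\le T$, as $s\to\infty$,
\[
f^\pm(v)=(1+o(1))\sqrt{2/\pi}\,n^{-3/2}\,y\,v .
\]
\end{lemma}

\begin{proof}
We may assume that $y\ge\pm\log^2s$. The event $\{\sigma>t\}$ requires $Y$ to stay above $-\log^2t$ for a time at least $t/2$. So the first bound follows from the reflection principle. Summing it over the times $2^is$ gives
\[
\mathbf E\log^2\sigma\le C\log^2s\,(1+y_+/\sqrt s).
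\]
Since $|Y_\sigma|=\log^2\sigma$, optional stopping shows that for all $t\ge s$
\begin{equation}\label{os}
\mathbf E[Y_t;\sigma>t]=y+O\big(\log^2s\,(1+y_+/\sqrt s)\big).
\end{equation}
On $\{\sigma>t\}$ we have $|Y_t|\le Y_t+2\log^2t$, and (a) follows.

For (b) let $t=\sqrt n$ and $u=n'-t\sim n$. Brownian motion started at $y'$ and killed at level $h$ has, after time $u$, the density
\begin{equation}\label{refl}
\frac{e^{-(y'-v)^2/(2u)}}{\sqrt{2\pi u}}\big(1-e^{-2(y'-h)(v-h)/u}\big)\le\sqrt{2/\pi}\,u^{-3/2}(y'-h)(v-h),\qquad y',v>h .
\end{equation}
The two sides are asymptotically equal when $|y'|,|v|,|h|\le n^{2/5}$. Apply the Markov property at time $t$, with $h=-\log^2n$, and use $\chi_{n'}\le1$. By (a), $\log^2n\;\mathbf P(\sigma>t)=o(1+y_+)$. So (a) gives the general upper bound. For $y\in K_s$ the error in \eqref{os} is $o(y)$, which gives the sharp upper bound.

For the lower bound let $\sigma'$ be the first time $t'$ at which $Y_{t'}=t'$. On $\{\sigma'>n'\}$ we have $\chi_{n'}\ge e^{-3/(8s)}$. For $y\in K_s$, Gaussian tail bounds give $\mathbf E[\sigma';\sigma'<\infty]\le Ce^{-cs}$. Optional stopping at $\min(\sigma,\sigma')$ therefore gives
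\[
\mathbf E[Y_t;\min(\sigma,\sigma')>t]=(1+o(1))\,y .
\]
The values $|Y_t|>n^{2/5}$ contribute $o(1)$ to this expectation. A Brownian bridge on $[t,n']$ from $y'\le n^{2/5}$ to $v\le T$ meets the line $Y_{t'}=t'$ with probability at most $e^{-c\sqrt n}$. Now apply \eqref{refl} with $h=\log^2n$.
\end{proof}

\end{document}
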